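\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\AJ}{\operatorname{AJ}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\van}{\mathrm{van}}

\begin{document}

\title[One-cycles on products of curves and Milnor K-theory]{One-cycles on products of curves and Milnor K-theory over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the integral $\ell$-adic cycle class map is an isomorphism for one-cycles on any product of curves over a finite field, and that any product of three curves has trivial third unramified cohomology. It follows that on an abelian variety over $\bar\F_p$, every class of degree at least three with coefficients in $\Z/\ell^r$ vanishes at the generic point. This answers a question of Bloch and Esnault for abelian varieties. Under the Tate and semi-simplicity conjectures, we obtain the same vanishing for reductions of $\ell$-adic classes on all smooth projective varieties over $\bar\F_p$.
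\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over a field $k$ and let $\ell$ be a prime invertible in $k$. By the Bloch--Kato conjecture \cite{MS,Voe}, restriction to the generic point defines a map to completed Milnor K-theory
$$
\rho^i_X:H^i(X,\Z_\ell(i))\longrightarrow \varprojlim_r H^i(k(X),\mu_{\ell^r}^{\otimes i})=K^M_i(k(X))\hat\otimes\Z_\ell .
$$
A class lies in its kernel if and only if each of its reductions modulo $\ell^r$ is supported on a divisor.

We consider the case where $k=\bar\F$ is the algebraic closure of a finite field $\F$ of characteristic $p$. For $i=2$ the kernel consists of the algebraic classes, and Schreieder \cite{Schr} used this to translate the Tate conjecture for divisors into Milnor K-theory. For $i\geq3$ it is unknown whether $\rho^i_X$ is ever nonzero. This problem goes back to Bloch and Esnault \cite[p.~305]{BE}, who proved non-vanishing results in characteristic zero; see also \cite[Remark 2.4]{Schr}.

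The arithmetic counterpart is a question of Colliot-Th\'el\`ene and Kahn \cite[Question 5.4]{CTK}: can $H^3_{nr}(X,\Q_\ell/\Z_\ell(2))$ be nonzero for a threefold $X$ over $\F$? Products of three curves have long been candidates. Our main result settles this case and determines the one-cycles on all products of curves, away from $p$.

\begin{theorem}\label{thm:main}
Let $X=C_1\times\dots\times C_d$ be a product of smooth projective geometrically connected curves over a finite field $\F$, and let $\ell$ be a prime invertible in $\F$.
\begin{enumerate}
\item The cycle class map
$$
\CH_1(X)\otimes\Z_\ell\longrightarrow H^{2d-2}(X,\Z_\ell(d-1))
$$
is an isomorphism.
\item If $d=3$, then $H^3_{nr}(X,\Q_\ell/\Z_\ell(2))=0$.
\end{enumerate}
\end{theorem}

The surjectivity in item (1) is the strong form of the integral Tate conjecture for one-cycles. By \cite[Proposition 3.2]{CT}, it implies the $\ell$-primary part of Colliot-Th\'el\`ene's local--global conjecture for zero-cycles on products of constant curves over global function fields.

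The closest earlier result is due to Scavia and Suzuki \cite{SS}. Building on work of Schoen \cite{Schoen99}, they proved the surjectivity and item (2) for the cube of the Fermat cubic curve, where $p\neq3$, and $\ell>3$ if $p\equiv1\bmod 3$. Other unconditional results concern conic bundles \cite{PS} and rationally connected fibrations over curves \cite{TX}. Over $\C$ the picture is very different: the cube of the Fermat cubic has infinite $\CH_1/\ell$ for infinitely many $\ell$, see \cite{Schoen02}.

Our second theorem addresses the question of Bloch and Esnault.

\begin{theorem}\label{thm:BE}
Let $X$ be a smooth projective variety over $\bar\F$ and let $\ell\neq p$. Then $\rho^i_X=0$ for all $i\geq3$ in each of the following cases:
\begin{enumerate}
\item $X$ is rationally dominated by a product of curves;
\item $X$ is arbitrary, and the Tate conjecture and the semi-simplicity of Frobenius hold for all smooth projective varieties over finite fields of characteristic $p$.
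\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:abelian}
Let $A$ be an abelian variety of dimension $g$ over $\F$ and let $\ell\neq p$.
\begin{enumerate}
\item The map $H^i(\bar A,\Z/\ell^r)\to H^i(\bar\F(A),\Z/\ell^r)$ is zero for all $i\geq3$ and $r\geq 1$.
\item We have $\CH^2(\bar A)\{\ell\}\cong H^3(\bar A,\Q_\ell/\Z_\ell(2))$.
\item The Abel--Jacobi map for one-cycles on $A$ is onto $H^1(\F,H^{2g-3}(\bar A,\Z_\ell(g-1)))$.
\end{enumerate}
\end{corollary}

We do not prove the Tate conjecture, so item (2) of Theorem \ref{thm:BE} remains conditional. It predicts that the cohomology of a smooth projective variety is invisible to $\rho^i_X$ beyond degree two. Some restriction to $\ell$-adic classes is necessary. Indeed, the Bockstein of a class in $H^3(X,\Z/\ell)$ that is supported on a divisor is algebraic, while the examples of Atiyah and Hirzebruch exist over $\bar\F$, see \cite{CTS}.

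The idea of the proof is as follows. Let $\omega\in H_2(C_1\times C_2)$ and let $\sigma$ be a torsion point on the Jacobian $J$ of $C_3$. If $\omega$ were the class of a curve, then the difference between this curve and its translate by $\sigma$ in $C_1\times C_2\times J$ would have Abel--Jacobi invariant $\omega\otimes\sigma$. In general, we construct a surface on which $\sigma$ acts, together with a class $\gamma$ above $\omega$, such that $\sigma\gamma-\gamma$ is algebraic even though $\gamma$ is not. This is enough to obtain the same invariant.

As in Schoen's work \cite{Schoen98,Schoen99}, the surface is found in a family by means of monodromy and Chebotarev's theorem. For the families used there, one needs the Tate conjecture in general. Our surfaces are quotients of squares of curves, and the required divisors are polynomials in Frobenius. The monodromy computation borrows the use of singular curves from Beauville \cite{Bea}, and that of Eichler transformations on abelian covers from Looijenga \cite{Loo}.

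\section{Preliminaries and conventions}

\subsection{Conventions}
The field $\F$ has $q$ elements, $\Frob$ is its arithmetic Frobenius, and $\bar Y=Y\times\bar\F$. Curves are smooth, projective and geometrically connected, unless they occur as singular members of a linear system. We write $M\{\ell\}$ for the $\ell$-primary torsion of an abelian group $M$, and $N^1$ for the subgroup of cohomology classes that vanish at the generic point.

For $Y$ projective and $W\subset Y$ closed, $H_j(Y)$ and $H_j(Y,W)$ denote the Borel--Moore homology of $\bar Y$ and $\bar Y\setminus\bar W$ with coefficients in $\Z_\ell$. We fix a generator of $\Z_\ell(1)$, and write Tate twists only to record the Galois action. For a curve $C$, the group $H_1(C)$ is the Tate module of its Jacobian, and $\Frob$ multiplies the intersection form $x\cdot y$ by $q$.

\subsection{The Abel--Jacobi map}\label{subsec:AJ}
For $Y$ smooth projective of dimension $d$ over $\F$, there is an exact sequence
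$$
0\to H^1(\F,H_3(Y)(-1))\to H^{2d-2}(Y,\Z_\ell(d-1))\to H_2(Y)(-1)^{\Frob}\to0 .
$$
If a one-cycle $z$ with coefficients in $\Z_\ell$ vanishes in $H_2(Y)$, then its class is an element $\AJ(z)$ of the group on the left. Up to sign, it is represented by $(\Frob-1)c$, where $c\in H_3(Y,|z|)(-1)$ is any class with boundary $z$, see \cite[\S9]{Jannsen}.

For a finitely generated $\Z_\ell$-module $T$ with continuous Galois action, we have $H^1(\F_{q^m},T)=T/(\Frob^m-1)$. Corestriction to $\F$ is the natural projection, and restriction from $\F$ is induced by $1+\Frob+\dots+\Frob^{m-1}$. In particular, the surjectivity of $\AJ$ may be checked after any finite extension of $\F$.

\subsection{Cycles of codimension two}
Let $Y$ be smooth projective over $\F$. By \cite{CTSS}, which relies on \cite{MS} and the Weil conjectures, there are isomorphisms of finite groups
\begin{equation}\label{eq:torsion}
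\begin{aligned}
H^3(Y,\Q_\ell/\Z_\ell(2))&\cong H^4(Y,\Z_\ell(2))\{\ell\},\\
N^1H^3(Y,\Q_\ell/\Z_\ell(2))&\cong\CH^2(Y)\{\ell\}.
\end{aligned}
\end{equation}
With coefficients $\Q_\ell/\Z_\ell(2)$, we also have the exact sequence of Bloch and Ogus \cite{BO}:
\begin{equation}\label{eq:BO}
H^3(Y)\longrightarrow H^3_{nr}(Y)\longrightarrow\CH^2(Y)\otimes\Q_\ell/\Z_\ell\longrightarrow H^4(Y).
\end{equation}

\section{Abel--Jacobi invariants from torsion translations}\label{sec:AJ}

In Sections \ref{sec:AJ}--\ref{sec:cycles} we fix curves $C_1,C_2,C_3$ of positive genus over $\F$ and a power $n>1$ of $\ell$. Let $J$ be the Jacobian of $C_3$ and put
$$
T_i:=H_1(C_i),\qquad T:=T_1\otimes T_2\otimes T_3(-1),\qquad \Delta:=J[n]=T_3/n .
$$
Then $T$ is a K\"unneth component of $H_3(C_1\times C_2\times J)(-1)$. We write $\partial_n:(T/n)^{\Frob}\to H^1(\F,T)$ for the Bockstein map.

Let $\Sigma$ be a smooth projective surface over $\F$ with morphisms $f:\Sigma\to C_1\times C_2$ and $\theta:\Sigma\to J$. Consider the $\Delta$-torsor
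$$
\pi:\Sigma':=\{(x,a)\in\Sigma\times J\mid na=\theta(x)\}\longrightarrow\Sigma .
$$
For $\gamma\in H_2(\Sigma')$, let $\omega(\gamma)$ be the component of $f_*\pi_*\gamma$ in $T_1\otimes T_2$. Let $\pr:H_3(\Sigma\times J)(-1)\to T$ be the $T$-component of $(f\times\mathrm{id})_*$.

\begin{lemma}\label{lem:AJ}
Assume that $(f,\theta)_*H_3(\Sigma)$ has trivial $T$-component. Let $z$ be a divisor on $\Sigma'$ with coefficients in $\Z_\ell$, whose homology class is $\sum_{\sigma\in\Delta}(\sigma-1)\gamma_\sigma$ for some $\gamma_\sigma\in H_2(\Sigma')$. Then $z$ vanishes in $H_2(\Sigma\times J)$, the element $\alpha:=\sum_\sigma\omega(\gamma_\sigma)\otimes\sigma$ of $T/n$ is Galois-invariant, and
$$
\pr(\AJ(z))=\pm\partial_n\alpha .
$$
\end{lemma}

\begin{proof}
Translations act trivially on the homology of $Y:=\Sigma\times J$, which gives the first claim. The morphism $(x,a)\mapsto(f(x),na-\theta(x))$ from $Y$ to $C_1\times C_2\times J$ sends $\Sigma'$ into $C_1\times C_2\times0$. It therefore induces an equivariant map
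$$
r:H_3(Y,\Sigma')(-1)\longrightarrow T .
$$
We claim that $r=n\cdot\pr$ on $H_3(Y)$. This is clear on $H_2(\Sigma)\otimes H_1(J)$. Both sides vanish on $H_3(\Sigma)$ by assumption, and on the other K\"unneth components for degree reasons.

Let $c\in H_3(Y,|z|)(-1)$ have boundary $z$. Then $n\cdot\pr((\Frob-1)c)=(\Frob-1)r(c)$. Hence $r(c)$ is invariant modulo $n$, and $\pr(\AJ(z))=\pm\partial_n(r(c)\bmod n)$.

It remains to compute $r(c)$ modulo $n$. Choose $p_\sigma\in H_1(J,\Delta)$ with boundary $[\sigma]-[0]$. Translation defines a map of pairs $m:(\Sigma'\times J,\Sigma'\times\Delta)\to(Y,\Sigma')$, and
$$
c':=\sum_\sigma m_*(\gamma_\sigma\times p_\sigma)
$$
has the same boundary in $H_2(\Sigma')$ as $c$. Thus $c-c'$ comes from $H_3(Y)$, and $r(c)\equiv r(c')\bmod n$. The composition of $m$ with the morphism that defines $r$ is $f\pi\times n$. Hence $r(c')=\sum_\sigma\omega(\gamma_\sigma)\otimes n_*p_\sigma$. This reduces to $\alpha$, because $n_*p_\sigma\in H_1(J,0)=T_3$ reduces to $\sigma$.
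\end{proof}

\section{A family of curves with large integral monodromy}\label{sec:monodromy}

\subsection{The family}\label{subsec:family}
Let $s\neq p,\ell$ be an odd prime, and assume that $J(\F)$ contains a point $\zeta$ of order $s$. The finite \'etale group $G:=\Delta\times\langle\zeta\rangle$ acts freely on
$$
Z':=(C_1\times C_2)^s\times J .
$$
Here $G$ acts on $J$ by translations, $\zeta$ permutes the $s$ copies of $C_1\times C_2$ cyclically, and $\Delta$ acts trivially on them. Put $Z:=Z'/G$.

Take the exterior product of ample line bundles on the $2s$ curves with twice the theta bundle on $J$, and let $L$ be its norm to $Z$. By \cite{Poonen}, there is a smooth surface $S\subset Z$ over $\F$ that is cut out by sections of high powers of $L$. For $N\gg0$, let $U\subset|L_S^N|$ be the locus of smooth curves. For a member $D$, we denote its preimage in $Z'$ by $D'$; it is connected.

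Fix a base point $D\in U(\bar\F)$. In the group ring of $G=G(\bar\F)$, consider the idempotent $\epsilon:=1-\frac1s\sum_j\zeta^j$, and put
$$
O:=\epsilon\Z_\ell[\langle\zeta\rangle],\qquad R:=\epsilon\Z_\ell[G]=\Z_\ell[\Delta]\otimes O,\qquad H:=\epsilon H_1(D').
$$
Inversion on $G$ defines an involution $r\mapsto\bar r$ of $R$. The element $u:=-\epsilon(\zeta+\dots+\zeta^{(s-1)/2})$ satisfies
\begin{equation}\label{eq:u}
u+\bar u=1\quad\text{in }R.
\end{equation}
The $R$-module $H$ carries the skew-hermitian form
$$
\langle x,y\rangle:=\sum_{\tau\in G}(x\cdot\tau y)\tau,
$$
which is linear in $x$. By the Lefschetz hyperplane theorem, $H$ surjects onto $\epsilon H_1(Z')$. If $H_\van$ denotes the kernel, then
$$
H/H_\van=(T_1\oplus T_2)\otimes O .
$$
The group $\Delta$ acts trivially on this quotient.

A \emph{Frobenius structure} on an $R$-module with a skew-hermitian form is a $\Frob$-semilinear bijection $g$ with $\langle gx,gy\rangle=q\Frob\langle x,y\rangle$. Any element of $\pi_1(U)$ of degree one, i.e.\ above $\Frob$, acts on $H$ as a Frobenius structure and induces $\Frob$ on $H/H_\van$.

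\begin{lemma}\label{lem:topology}
Fix an integer $b$ and let $N\gg0$. Then $H$ is a projective $R$-module and its form is perfect. Moreover, there are a closed subgroup $\Gamma$ of the image of $\pi_1(\bar U)$ in $\operatorname{Aut}(H)$ and a subset $\mathcal V\subset H_\van$ with the following properties.
\begin{enumerate}
\item The maps $t_\delta(x)=x+\langle x,\delta\rangle\delta$ with $\delta\in\mathcal V$ lie in $\Gamma$. The group they generate acts transitively on $\mathcal V/\pm1$, and $\mathcal V$ spans $H_\van$ over $\Z_\ell$.
\item There is a $\Z_\ell$-submodule $P\subset H_\van$ of rank at least $b$ which meets $\mathcal V$, and on which the form is $\Z_\ell$-valued, alternating and unimodular.
\item If $\ell$ is odd, then $\Gamma$ contains $\operatorname{Sp}(P)$. If $\ell=2$, then $\Gamma$ contains the stabilizer in $\operatorname{Sp}(P)$ of a quadratic refinement $\mathfrak q:P\to\Z/2$ of the form. Here $\operatorname{Sp}(P)$ acts $R$-linearly on $RP$ and trivially on $(RP)^\perp$.
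\end{enumerate}
\end{lemma}

\begin{proof}
The curves $C_i$, and with them $G$, $Z$, $L$ and $S$, lift to $W(\bar\F)$. Choose a Lefschetz pencil in $|L^N_S|$ over $\bar\F$, see \cite[Exp.~XVII]{SGA7}, and lift it as well. We may assume that it contains the base point. Its singular members lie over disjoint sections of $\mathbb P^1_{W(\bar\F)}$. Their preimages in $Z'$ are nodal, so the local monodromy is unipotent and hence tame.

By the specialization theorem for the tame fundamental group \cite[Exp.~XIII]{SGA1}, the pencil has the same monodromy group $\Gamma$ over $\bar\F$ as over $\C$, for any embedding $W(\bar\F)\subset\C$. By Zariski's theorem, $\Gamma$ is the closure of the topological monodromy group of the complete linear system. We may therefore argue over $\C$.

A cell decomposition of $D$ gives a complex of free $\Z_\ell[G]$-modules which computes $H_*(D')$. Its $\epsilon$-part has homology only in degree one. Hence $H$ has finite projective dimension over $\Z_\ell[G]$. As it is free over $\Z_\ell$, it is projective. The form is perfect by Poincar\'e duality.

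The kernel of $\pi_1(D)\to\pi_1(S)=\pi_1(Z)$ is normally generated by the vanishing loops. Each of them lifts to $|G|$ disjoint loops on $D'$. Let $\mathcal V$ consist of the $\epsilon$-parts of the classes of all these lifts. Then $\mathcal V$ spans $H_\van$, and the maps $t_\delta$ generate the topological monodromy by the Picard--Lefschetz formula. Consider the pairs which consist of a one-nodal member and a point of $Z'$ above its node. They form an open subset of a projective bundle over the connected surface $S\times_ZZ'$. Hence all elements of $\mathcal V$ are conjugate up to sign, which proves (1).

Fix $a\geq3$ with $a(a-1)\geq b$. For $N\gg0$, some member has the singularity $x^a+y^{a+1}=0$ and no other, and the linear system induces a versal deformation of it. The Milnor fibre lies in a small ball, so it lifts to $|G|$ disjoint copies in $D'$. Let $P$ be the $\epsilon$-part of the first homology of one copy. The Milnor fibre has connected boundary, so the Milnor lattice is unimodular of rank $a(a-1)$. This proves (2).

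The singularity deforms to $E_6$. By a theorem of Janssen \cite{Janssen}, see also \cite{Bea}, the monodromy group of a unimodular alternating vanishing lattice which contains $E_6$ is either the full symplectic group over $\Z$ or the stabilizer of a quadratic refinement modulo $2$. Passing to the $\ell$-adic closure gives (3).
\end{proof}

\subsection{Eichler transformations}\label{subsec:Eichler}
Fix $k\geq1$ and apply Lemma \ref{lem:topology} with $b=12k|G|+4$. We call a pair $e,f\in P$ \emph{admissible} if $\langle f,e\rangle=1$ and, in case $\ell=2$, also $\mathfrak q(e)=\mathfrak q(f)=0$. Then $(f,-e)$ is admissible too.

Orthogonality to $6k$ vectors of $H$ imposes at most $6k|G|$ linear conditions on $P$. Their common kernel contains a unimodular sublattice of rank four. Hence:
\begin{equation}\label{eq:room}
\text{any $6k$ vectors of $H$ are orthogonal to some admissible pair.}
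\end{equation}

Let $(e,f)$ be admissible, let $w\in H$ be orthogonal to $e$ and $f$, and let $\mu\in R$ satisfy $\mu-\bar\mu=\langle w,w\rangle$. By \eqref{eq:u}, one may take $\mu=u\langle w,w\rangle$. Then
$$
E(e,w,\mu):x\longmapsto x+\langle x,e\rangle w+\langle x,w\rangle e+\mu\langle x,e\rangle e
$$
is an isometry of $H$, and
\begin{equation}\label{eq:product}
E(e,w,\mu)E(e,w',\mu')=E(e,w+w',\mu+\mu'+\langle w',w\rangle).
\end{equation}

\begin{lemma}\label{lem:Eichler}
If $w\in H_\van$, then $E(e,w,\mu)\in\Gamma$ for all $(e,f)$ and $\mu$ as above.
\end{lemma}

\begin{proof}
Call $w\in H_\van$ good if $E(e,w,\mu)\in\Gamma$ for some $\mu$ and some admissible pair orthogonal to $w$. This condition does not depend on the pair. Indeed, two such pairs that are orthogonal to each other are exchanged by an element of $\Gamma$ which fixes $w$, by Lemma \ref{lem:topology}(3). In general we pass through a third pair, using \eqref{eq:room}.

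By \eqref{eq:room} and \eqref{eq:product}, and since $\Gamma$ is closed, the good vectors form a $\Z_\ell$-module. This module is stable under $t_\delta^{\pm1}$: choose the pair orthogonal to $w$ and $\delta$, and conjugate by $t_\delta^{\pm1}$. It contains every $w\in P$ by Lemma \ref{lem:topology}(3); for $\ell=2$, note that $E(e,w,\mu)$ preserves $\mathfrak q$ if $\mu\in\Z_2$ lifts $\mathfrak q(w)$. So it contains $\mathcal V$, and hence all of $H_\van$.

Finally, choose an admissible pair $(e',f')$ orthogonal to $(e,f)$, and let $r\in R$. By \eqref{eq:product}, a commutator of the transformations attached to the good vectors $e'$ and $rf'$ equals $E(e,0,r+\bar r)$. By \eqref{eq:u}, every $c\in R$ with $c=\bar c$ has the form $r+\bar r$. Thus all values of $\mu$ occur.
\end{proof}

Let $I\subset\Z_\ell[\Delta]$ be the augmentation ideal and put $V:=IH\otimes\Q_\ell$. Then $H\otimes\Q_\ell=V\oplus(H\otimes\Q_\ell)^\Delta$, and we extend endomorphisms of $V$ by zero on the second summand.

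\begin{lemma}\label{lem:Lie}
The Lie algebra of $\Gamma$ contains every skew-adjoint $R$-linear endomorphism of $V$ whose trace over $R\otimes\Q_\ell$ is zero.
\end{lemma}

\begin{proof}
Over $\bar\Q_\ell$ we have $V=\bigoplus_\psi V_\psi$, where $\psi$ runs through the characters of $G$ that are nontrivial on $\Delta$ and on $\zeta$. The space $V_\psi$ is dual to $V_{\psi^{-1}}$, and $\psi\neq\psi^{-1}$. So the endomorphisms in question form the product of the algebras $\mathfrak{sl}(V_\psi)$ over the pairs $\{\psi,\psi^{-1}\}$.

Fix an admissible pair $(e,f)$. Write $V_\psi=\Pi_\psi\oplus\Pi'_\psi$, where the two nonzero summands come from $Re+Rf$ and from its orthogonal complement. Let $w\in V\subset H_\van\otimes\Q_\ell$ be orthogonal to $e$ and $f$. By Lemma \ref{lem:Eichler}, the Lie algebra contains $x\mapsto\langle x,e\rangle w+\langle x,w\rangle e$, and the same map with $f$ in place of $e$. After extending scalars, we may take $w\in\Pi'_\psi$ or $w\in\Pi'_{\psi^{-1}}$. This yields all maps $\Pi_\psi\to\Pi'_\psi$ and $\Pi'_\psi\to\Pi_\psi$ in the factor $\mathfrak{sl}(V_\psi)$, and these generate that factor.
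\end{proof}

\subsection{Prescribing Frobenius on a submodule}

\begin{proposition}\label{prop:embedding}
Let $M$ be a free $R$-module of rank $k$ with a possibly degenerate skew-hermitian form and a Frobenius structure $g_M$. Let $\iota_0:M\to H/H_\van$ be $R$-linear with $\iota_0g_M=\Frob\circ\iota_0$. Then there are an $R$-linear lift $\iota:M\to H$ which preserves the forms, and an element $g\in\pi_1(U)$ of degree one, such that $g\iota=\iota g_M$.
\end{proposition}

\begin{proof}
Let $m_1,\dots,m_k$ be a basis of $M$ and lift $\iota_0(m_i)$ to $v_i\in H$. By \eqref{eq:room}, there are $k$ admissible pairs $(e_i,f_i)$, orthogonal to each other and to all $v_j$. Put
$$
c_{ij}:=\langle m_i,m_j\rangle-\langle v_i,v_j\rangle,\qquad \iota(m_i):=v_i+f_i-\sum_juc_{ij}e_j .
$$
By \eqref{eq:u}, $\iota$ preserves the forms. Moreover, $\langle\iota(m_i),e_j\rangle=\delta_{ij}$.

Let $g_0\in\pi_1(U)$ have degree one, and put $x_i:=g_0\iota(m_i)$ and $x'_i:=\iota(g_Mm_i)$. These two tuples have the same Gram matrix, and $x_i'-x_i\in H_\van$. From the vectors $e_j$ we obtain $y_j,y_j'\in H_\van$ with $\langle x_i,y_j\rangle=\langle x'_i,y'_j\rangle=\delta_{ij}$. It suffices to find $\gamma\in\Gamma$ with $\gamma x_i=x_i'$ for all $i$, since $\gamma g_0$ then has the required property.

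Choose the pairs $(e_i,f_i)$ anew, orthogonal to each other and to all $x_j,x_j',y_j,y_j'$. The product of the maps $E(f_j,y_j,u\langle y_j,y_j\rangle)\in\Gamma$ sends $x_i$ to $z_i:=x_i+f_i$. In the same way, we move $x_i'$ to $z_i':=x_i'+f_i$.

We now move $z_j$ to $z_j'$ for $j=1,\dots,k$ in turn. Assume that $z_i=z_i'$ for $i<j$, and that the other $z_i$ have only been changed by combinations of $e_1,\dots,e_{j-1}$. Then $w:=z_j'-z_j$ lies in $H_\van$ and is orthogonal to $e_j$ and $f_j$. Since the Gram matrices agree, $w$ is also orthogonal to $z_i$ for $i<j$.

Hence $E(e_j,w,\mu)$ fixes $z_i$ for $i<j$, changes $z_i$ for $i>j$ by multiples of $e_j$, and sends $z_j$ to $z_j'+ce_j$ for some $c\in R$. As it is an isometry, $c=\bar c$. Replacing $\mu$ by $\mu-c$ completes the induction step.
\end{proof}

\section{Construction of one-cycles}\label{sec:cycles}

\begin{theorem}\label{thm:AJ}
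Every element of $H^1(\F,T)$ is the $T$-component of the Abel--Jacobi invariant of a homologically trivial one-cycle on $C_1\times C_2\times C_3$ with coefficients in $\Z_\ell$.
\end{theorem}

\begin{proof}
By Section \ref{subsec:AJ} we may enlarge $\F$. We thus assume that $C_3$ has a rational point and that $\zeta$ exists as in Section \ref{subsec:family}. The Poincar\'e divisor on $J\times C_3$ induces an isomorphism $H_1(J)\to H_1(C_3)$. Hence it suffices to construct the cycle on $C_1\times C_2\times J$.

The group $H^1(\F,T)$ is finite for weight reasons, and we choose $n$ to annihilate it. Any of its elements is then $\partial_n\alpha$ for some $\alpha\in(T/n)^{\Frob}$. Let $(b_j)$ and $(b_j^*)$ be bases of $T_2$ with $b_i\cdot b^*_j=\delta_{ij}$. Choose linear maps $a_\sigma:T_2\to T_1$ such that
\begin{equation}\label{eq:alpha}
\alpha=\sum_{\sigma\in\Delta}\sum_ja_\sigma(b_j)\otimes b_j^*\otimes\sigma .
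\end{equation}

\emph{Step 1: a module which encodes $\alpha$.}
Define $a:T_2\to T_1\otimes I$ by $a(b):=\sum_\sigma a_\sigma(b)\otimes(\sigma-1)$. Since $I/I^2\cong\Delta$ and $\alpha$ is invariant, $a$ is equivariant modulo $I^2$. So there are linear maps $d_\sigma:T_2\to T_1\otimes I$ with
\begin{equation}\label{eq:defect}
\Frob(a(b))-a(\Frob b)=\sum_\sigma(\Frob(\sigma)-1)d_\sigma(b).
\end{equation}

Let $M:=M_1\oplus M_2$, where
$$
M_1:=(T_1\otimes R)\oplus\bigoplus_{\sigma\in\Delta}(T_2\otimes R)[\sigma],\qquad M_2:=T_2\otimes R,
$$
and the symbols $[\sigma]$ label the summands. We give $M$ the skew-hermitian form for which $M_1$ and $M_2$ are totally isotropic, $T_1\otimes R$ lies in the radical, and
$$
\langle b[\sigma],b'\rangle=b\cdot b'\qquad\text{for }b\in T_2,\ b'\in T_2\subset M_2 .
$$
Let $g_M$ be the semilinear map that equals $\Frob$ on $T_1\otimes R$ and on $M_2$, and satisfies
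$$
g_M(b[\sigma])=\Frob(b)[\Frob\sigma]-d_\sigma(b).
$$
This is a Frobenius structure.

Define an $R$-linear map $\iota_0:M\to(T_1\oplus T_2)\otimes O$ by
$$
v\mapsto v\otimes(1-\zeta)\ \ (v\in T_1),\qquad b[\sigma]\mapsto0,\qquad b'\mapsto b'\otimes\epsilon .
$$
It is equivariant, because it vanishes on $T_1\otimes I$. Finally, put
$$
\kappa(b):=\sum_\sigma(\sigma-1)\bigl(a_\sigma(b)+b[\sigma]\bigr)\in IM_1 .
$$
By \eqref{eq:defect}, we have $g_M\kappa(b)=\kappa(\Frob b)$.

\emph{Step 2: a projector.}
Take $k=\operatorname{rank}M$ in Section \ref{subsec:Eichler}, and let $\iota$ and $g$ be as in Proposition \ref{prop:embedding}. Put $x_j:=\iota\kappa(b_j)$ and $y_j:=\iota(b_j^*)$, where $b_j^*$ is viewed in $M_2$. Define
$$
\phi:=\sum_j\langle-,y_j\rangle x_j\in\End_R(H).
$$
The tensor $\sum_jx_j\otimes y_j$ is multiplied by $q$ under $g$, so $\phi$ commutes with $g$. Moreover,
\begin{equation}\label{eq:phi}
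\phi=\sum_\sigma(\sigma-1)\phi_\sigma,\qquad\phi_\sigma:=\sum_j\langle-,y_j\rangle\,\iota\bigl(a_\sigma(b_j)+b_j[\sigma]\bigr).
\end{equation}

We have $\langle x_i,x_j\rangle=\langle y_i,y_j\rangle=0$ and $\langle x_i,y_j\rangle=\delta_{ij}\sum_\sigma(\sigma-1)$. The last sum acts on $V$ as $-|\Delta|$. Hence $\varpi:=-\phi/|\Delta|$ is an idempotent endomorphism of $V$ whose trace is the integer $\operatorname{rank}T_2$. Its adjoint satisfies $\varpi\varpi^*=\varpi^*\varpi=0$.

By Lemma \ref{lem:Lie}, $\exp(\lambda(\varpi-\varpi^*))\in\Gamma$ for all small $\lambda\in\Q_\ell$. This element commutes with $g$ and $\varpi$. It acts by $e^\lambda$ on the image of $\varpi$, and its eigenvalues on the kernel are $e^{-\lambda}$ and $1$.

Choose $m\geq1$ such that $\Frob^m$ acts trivially on $G$. After multiplying $g$ by the above element for a general small $\lambda$, we may assume that $g^m$ has no common eigenvalue on the image and the kernel of $\varpi$ in $H\otimes\Q_\ell$. Thus $\varpi$ is a spectral projector of $g^m$.

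\emph{Step 3: approximation by Frobenius elements.}
Let $h\in\pi_1(U)$ be close to $g$. By Hensel's lemma, $h^m$ has a spectral projector $\varpi_h\in\Q_\ell[h^m]$ close to $\varpi$. It is $R$-linear and commutes with $h$. It vanishes on the $\Delta$-invariants, as it induces an idempotent close to zero there.

Since $I\cdot\End_R(H)$ is a lattice in $\End_R(V)$, it follows for $h$ close enough to $g$ that
\begin{equation}\label{eq:phi'}
\phi':=-|\Delta|\varpi_h=\sum_\sigma(\sigma-1)\phi'_\sigma\quad\text{with}\quad\phi'_\sigma\in\phi_\sigma+n\End_R(H).
\end{equation}
By Chebotarev's theorem, we may take $h$ to be a Frobenius element of a closed point $t\in U$. As $g$ has degree one, we may also assume that $\deg t$ is prime to $\ell$.

From now on, $D'$ is the curve above $t$, defined over the residue field $\F'$ of $t$. Transport along a suitable path in $\bar U$ identifies $H$ with $\epsilon H_1(D')$, and $h$ with the action of the Frobenius endomorphism of $D'$. It respects the $G$-action, the form, and the map to $H_1(Z')$.

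\emph{Step 4: the cycle.}
Let $B:=D'/\Delta$, a curve on $Z'/\Delta=(C_1\times C_2)^s\times J$. Let $\beta_i:B\to C_i$ be the projection to the first copy of $C_i$, and $\beta:B\to J$ the projection to $J$. We apply Section \ref{sec:AJ} over $\F'$ to
$$
\Sigma:=B\times B,\qquad f:=\beta_1\times\beta_2,\qquad\theta(x,y):=\beta(x)-\beta(y).
$$

The class of $D'$ in $Z'$ is proportional to a power of a sum of divisor classes pulled back from the factors. Hence $(\beta_i,\beta)_*[B]$ has no component in $T_i\otimes T_3$. Since $H_3(\Sigma)$ is spanned by $[B]\times H_1(B)$ and $H_1(B)\times[B]$, the hypothesis of Lemma \ref{lem:AJ} holds.

The difference of the $J$-coordinates defines a surjection $\varrho:D'\times D'\to\Sigma'$. It is invariant for the diagonal action of $\Delta$ and equivariant for the action on the first factor. As $H$ is projective and its form is perfect, $x\otimes y\mapsto\langle-,y\rangle x$ identifies the coinvariants $(H\otimes H)_G$ with $\End_R(H)$. We therefore get a $\Delta$-linear and Galois-equivariant map
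$$
c:\End_R(H)\longrightarrow H_2(\Sigma')(-1),\qquad\langle-,y\rangle x\longmapsto\varrho_*\sum_{i\in\Z/s}\zeta^ix\times\zeta^iy .
$$

The endomorphism $\phi'$ is a polynomial in $\zeta$ and Frobenius with coefficients in $\Q_\ell$. Hence $c(\phi')$ is Galois-invariant, and a nonzero multiple of it lies in $\operatorname{NS}(\bar\Sigma')\otimes\Z_\ell$. By the Kummer sequence, this subgroup of $H_2(\Sigma')(-1)=H^2(\bar\Sigma',\Z_\ell(1))$ has torsion-free quotient, so it contains $c(\phi')$. By Lang's theorem and the vanishing of the Brauer group of $\F'$, there is a divisor $z$ on $\Sigma'$ over $\F'$, with coefficients in $\Z_\ell$, whose class is
$$
c(\phi')=\sum_\sigma(\sigma-1)c(\phi'_\sigma).
$$

It remains to compute $\omega(c(\phi'_\sigma))$ modulo $n$. For $i=1,2$, the projection to the first copy of $C_i$ induces $\mathrm{id}\otimes\chi$ on $T_i\otimes O$, where $\chi$ extracts the coefficient of $1\in\langle\zeta\rangle$. We have
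$$
\sum_{i\in\Z/s}\chi(\zeta^i(1-\zeta))\chi(\zeta^i\epsilon)=\chi(\epsilon)-\chi(\zeta^{-1}\epsilon)=1 .
$$
By \eqref{eq:phi}, \eqref{eq:phi'} and the definition of $\iota_0$, this gives
$$
\omega(c(\phi'_\sigma))\equiv\sum_ja_\sigma(b_j)\otimes b_j^*\mod n .
$$
By \eqref{eq:alpha} and Lemma \ref{lem:AJ}, $\pr(\AJ(z))$ is the restriction of $\pm\partial_n\alpha$ to $\F'$. Pushing $z$ forward to $C_1\times C_2\times J$ over $\F$, we obtain a cycle whose invariant has $T$-component $\pm\deg(t)\,\partial_n\alpha$. This proves the theorem, since $\deg t$ is prime to $\ell$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We use covariant Chow motives with coefficients in $\Z_\ell$. A curve $C$ over $\F$ has a zero-cycle of degree one, which gives a self-dual decomposition $h(C)=h_0\oplus h_1\oplus h_2$. For a product of curves $X$ we get $h(X)=\bigoplus_wh_w(X)$, where $h_w(X)$ has homology $H_w(X)$. The cycle class map is the direct sum of the maps
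\begin{equation}\label{eq:pieces}
\begin{aligned}
\CH_1(h_2(X))&\longrightarrow H_2(X)(-1)^{\Frob},\\
\CH_1(h_3(X))&\longrightarrow H^1(\F,H_3(X)(-1)),
\end{aligned}
\end{equation}
and of the zero map on the other summands. For $w\leq3$, each K\"unneth summand of $h_w(X)$ involves at most three of the curves.

\begin{proposition}\label{prop:three}
Theorem \ref{thm:main} holds for $d\leq3$.
\end{proposition}

\begin{proof}
Adding factors $\mathbb P^1$, we may assume $d=3$. The first map in \eqref{eq:pieces} is onto by Tate's theorem \cite{Tate}. The second is onto on the summands $h_1\otimes h_2$ by Lang's theorem. It is onto on $h_1\otimes h_1\otimes h_1$ by Theorem \ref{thm:AJ}; this summand is zero if some factor has genus zero. So the cycle class map is surjective.

Its kernel is torsion by Soul\'e \cite[Th\'eor\`eme 3]{Soule}. Hence $\CH^2(X)\{\ell\}$ surjects onto $H^4(X,\Z_\ell(2))\{\ell\}$. Comparing orders in \eqref{eq:torsion}, we see that this surjection is bijective and that
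\begin{equation}\label{eq:N1}
H^3(X,\Q_\ell/\Z_\ell(2))=N^1H^3(X,\Q_\ell/\Z_\ell(2)).
\end{equation}
This proves item (1). It follows that the last map in \eqref{eq:BO} is injective, while the first is zero by \eqref{eq:N1}. This proves item (2).
\end{proof}

The next lemma adapts the norm argument behind the vanishing of $K_2$ of a finite field; compare \cite{Kahn}.

\begin{lemma}\label{lem:product}
Let $Y,Y'$ be products of at most three curves over $\F$. Then $z\times z'=0$ in $\CH_2(Y\times Y')\otimes\Z_\ell$ for all $z\in\CH_1(h_3(Y))$ and $z'\in\CH_1(h_3(Y'))$.
\end{lemma}

\begin{proof}
Put $\Lambda:=H_3(Y)(-1)$ and $\Lambda':=H_3(Y')(-1)$. By Proposition \ref{prop:three}, the group $\CH_1(h_3(Y))$ over $\F_{q^m}$ equals $\Lambda/(\Frob^m-1)$, and likewise for $Y'$. The exterior product over $\F_{q^m}$, followed by the norm to $\F$, thus defines a Frobenius-invariant pairing
$$
\Lambda\otimes\Lambda'\longrightarrow\CH_2(Y\times Y')\otimes\Z_\ell .
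$$
The coinvariants of $\Lambda\otimes\Lambda'$ are finite for weight reasons. So this pairing is killed by a power $\ell^c$ that does not depend on $m$.

Choose $m$ such that $1+\Frob+\dots+\Frob^{m-1}$ vanishes on $\Lambda'/\ell^c$. Then $z'$ becomes divisible by $\ell^c$ over $\F_{q^m}$, while $z$ is a norm from $\F_{q^m}$. The projection formula gives $z\times z'=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:three}, it remains to show that $\CH_1(h_w(X))=0$ for $w\geq4$. Every one-cycle is a combination of norms of images of curves defined over finite extensions of $\F$. Replacing $\F$ by such an extension, it suffices to treat the image of a morphism $(f_1,\dots,f_d):C\to X$ from a curve $C$.

The induced map $h(C)\to h(C)^{\otimes d}\to h(X)$ is obtained by composition and tensor product from the diagonal $h(C)\to h(C)\otimes h(C)$ and the maps $f_i$. These correspondences are one-cycles on $C^3$ and on $C\times C_i$. By Proposition \ref{prop:three}, each is the sum of an element of $\CH_1(h_2)$, which preserves the index $w$, and an element of $\CH_1(h_3)$, which raises it by one.

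Since $[C]\in\CH_1(h_2(C))$, the component of its image in $\CH_1(h_w(X))$ is a sum of terms that each involve $w-2$ correspondences of the second kind. For $w\geq4$, such a term is the image, under some correspondence, of the exterior product of two of them. It therefore vanishes by Lemma \ref{lem:product}.
\end{proof}

\section{Vanishing in completed Milnor K-theory}

\begin{proof}[Proof of Theorem \ref{thm:BE}]
Let $K$ be a field containing $\bar\F$. By the Bloch--Kato conjecture, $H^i(K,\Z/\ell^r)$ is the $\ell^r$-torsion of $H^i(K,\Q_\ell/\Z_\ell)$. Hence the target of $\rho^i_X$ is torsion-free.

Let $Y$ be a product of three curves over $\bar\F$. Passing to the limit over finite fields in \eqref{eq:N1}, we see that $H^3(Y,\Q_\ell/\Z_\ell)$ vanishes at the generic point. By the previous paragraph, so does $H^3(Y,\Z/\ell^r)$. Thus $\rho^3_Y=0$.

Now let $Y$ be any product of curves and $i\geq3$. A K\"unneth monomial of degree $i$ is a multiple either of the class of a point on one factor, or of a product of classes of degree one on three factors. In both cases it lies in the kernel of $\rho^i_Y$. So $\rho^i_Y=0$.

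To prove item (1), let $Y\dashrightarrow X$ be dominant and let $\alpha\in H^i(X,\Z_\ell(i))$. Pulling $\alpha$ back by the closure of the graph shows that $\rho^i_X(\alpha)$ vanishes over $\bar\F(Y)$. This field is finite over a purely transcendental extension of $\bar\F(X)$. Milnor K-theory modulo $\ell^r$ injects under purely transcendental extensions. By a norm argument, $\rho^i_X(\alpha)$ is therefore torsion, hence zero.

To prove item (2), we first note that correspondences preserve the kernel of $\rho^i$. Let $W\subset Y\times X$ be a subvariety of dimension $\dim X$, and let $\beta\in N^1H^i(Y,\Z/\ell^r)$. If $W$ does not dominate $X$, then $W_*\beta$ vanishes at the generic point. Otherwise its restriction to that point is the corestriction of $\beta|_{\bar\F(W)}$. This is zero, because $\beta$ vanishes on every local ring of $Y$ by \cite{BO}. It thus suffices to span $H^i(X,\Q_\ell)$ by images of the groups $H^i(Y,\Q_\ell)$ under correspondences, with $Y$ a product of curves.

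Choose a model of $X$ over $\F_q$. By the Weil conjectures, each eigenvalue $\mu$ of the geometric Frobenius on $H^i(X,\Q_\ell)$ is an algebraic integer all of whose conjugates have absolute value $(q^i)^{1/2}$. By Honda's theorem \cite{Honda}, it is a Frobenius eigenvalue on the first cohomology of an abelian variety over $\F_{q^i}$, and hence of a curve $C$ over that field.

The geometric Frobenius of $\F_{q^i}$ has the eigenvalues $\mu^i$ on $H^i(X,\Q_\ell)$. Each of them occurs on $H^1(\bar C,\Q_\ell)^{\otimes i}\subset H^i(\bar C^i,\Q_\ell)$ for a suitable $C$. By semi-simplicity, $H^i(X,\Q_\ell)$ is spanned by images of equivariant maps from such groups. By the Tate conjecture for $C^i\times X$, these maps are induced by correspondences.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:abelian}]
An abelian variety is dominated by a product of curves and has torsion-free cohomology. So item (1) follows from Theorem \ref{thm:BE}. Item (2) follows from item (1) and from \eqref{eq:torsion}, after passing to the limit over finite fields.

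For item (3) we may enlarge $\F$, and choose a curve $C\subset A$ such that $H_1(C)\to H_1(A)$ is onto. The sum map $C^3\to A$ sends $H_1(C)^{\otimes3}$ onto $H_3(A)=\bigwedge^3H_1(A)$. Since $H^1(\F,-)$ is right exact, the claim follows from Theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{CTSS83}

\bibitem[Bea86]{Bea} A.~Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math.\ 1194 (1986), 8--18.

\bibitem[BE96]{BE} S.~Bloch and H.~Esnault, \emph{The coniveau filtration and non-divisibility for algebraic cycles}, Math.\ Ann.\ 304 (1996), 303--314.

\bibitem[BO74]{BO} S.~Bloch and A.~Ogus, \emph{Gersten's conjecture and the homology of schemes}, Ann.\ Sci.\ \'ENS 7 (1974), 181--201.

\bibitem[CT99]{CT} J.-L.~Colliot-Th\'el\`ene, \emph{Conjectures de type local-global sur l'image des groupes de Chow dans la cohomologie \'etale}, Proc.\ Sympos.\ Pure Math.\ 67 (1999), 1--12.

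\bibitem[CTK13]{CTK} J.-L.~Colliot-Th\'el\`ene and B.~Kahn, \emph{Cycles de codimension $2$ et $H^3$ non ramifi\'e pour les vari\'et\'es sur les corps finis}, J.\ K-Theory 11 (2013), 1--53.

\bibitem[CTSS83]{CTSS} J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc and C.~Soul\'e, \emph{Torsion dans le groupe de Chow de codimension deux}, Duke Math.\ J.\ 50 (1983), 763--801.

\bibitem[CTS10]{CTS} J.-L.~Colliot-Th\'el\`ene and T.~Szamuely, \emph{Autour de la conjecture de Tate \`a coefficients $\Z_\ell$ pour les vari\'et\'es sur les corps finis}, Clay Math.\ Proc.\ 9 (2010), 83--98.

\bibitem[Hon68]{Honda} T.~Honda, \emph{Isogeny classes of abelian varieties over finite fields}, J.\ Math.\ Soc.\ Japan 20 (1968), 83--95.

\bibitem[Jan90]{Jannsen} U.~Jannsen, \emph{Mixed motives and algebraic K-theory}, Lecture Notes in Math.\ 1400, 1990.

\bibitem[Jns83]{Janssen} W.~A.~M.~Janssen, \emph{Skew-symmetric vanishing lattices and their monodromy groups}, Math.\ Ann.\ 266 (1983), 115--133.

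\bibitem[Kah92]{Kahn} B.~Kahn, \emph{Nullit\'e de certains groupes attach\'es aux vari\'et\'es semi-ab\'eliennes sur un corps fini; application}, C.~R.\ Acad.\ Sci.\ Paris 314 (1992), 1039--1042.

\bibitem[Loo97]{Loo} E.~Looijenga, \emph{Prym representations of mapping class groups}, Geom.\ Dedicata 64 (1997), 69--83.

\bibitem[MS82]{MS} A.~S.~Merkurjev and A.~A.~Suslin, \emph{K-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv.\ Akad.\ Nauk SSSR Ser.\ Mat.\ 46 (1982), 1011--1046.

\bibitem[PS16]{PS} R.~Parimala and V.~Suresh, \emph{Degree $3$ cohomology of function fields of surfaces}, Int.\ Math.\ Res.\ Not.\ (2016), 4341--4374.

\bibitem[Poo04]{Poonen} B.~Poonen, \emph{Bertini theorems over finite fields}, Ann.\ of Math.\ 160 (2004), 1099--1127.

\bibitem[SS26]{SS} F.~Scavia and F.~Suzuki, \emph{Vanishing of degree $3$ unramified cohomology over finite fields}, arXiv:2609.36188.

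\bibitem[Sch98]{Schoen98} C.~Schoen, \emph{An integral analog of the Tate conjecture for one-dimensional cycles on varieties over finite fields}, Math.\ Ann.\ 311 (1998), 493--500.

\bibitem[Sch99]{Schoen99} C.~Schoen, \emph{On the image of the $l$-adic Abel--Jacobi map for a variety over the algebraic closure of a finite field}, J.\ Amer.\ Math.\ Soc.\ 12 (1999), 795--838.

\bibitem[Sch02]{Schoen02} C.~Schoen, \emph{Complex varieties for which the Chow group mod $n$ is not finite}, J.\ Algebraic Geom.\ 11 (2002), 41--100.

\bibitem[Schr24]{Schr} S.~Schreieder, \emph{Remarks on Milnor K-theory and Tate's conjecture for divisors}, arXiv preprint, 2024.

\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math.\ 224, 1971.

\bibitem[SGA7]{SGA7} P.~Deligne and N.~Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math.\ 340, 1973.

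\bibitem[Sou84]{Soule} C.~Soul\'e, \emph{Groupes de Chow et K-th\'eorie de vari\'et\'es sur un corps fini}, Math.\ Ann.\ 268 (1984), 317--345.

\bibitem[Tat66]{Tate} J.~Tate, \emph{Endomorphisms of abelian varieties over finite fields}, Invent.\ Math.\ 2 (1966), 134--144.

\bibitem[TX26]{TX} Z.~Tian and Z.~Xu, \emph{Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties}, arXiv:2612.03876.

\bibitem[Voe11]{Voe} V.~Voevodsky, \emph{On motivic cohomology with $\Z/l$-coefficients}, Ann.\ of Math.\ 174 (2011), 401--438.

\end{thebibliography}

\end{document}
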